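\documentclass{amsart}
\usepackage{parskip,hyperref,enumitem}
\usepackage{mathtools,amssymb,amsthm}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fpbar}{\overline{\FF}_p}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\hW}{\widehat{\mathcal{W}}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{q}[thm]{Question}

\title{Dense orbits of self-maps of projective space in characteristic $p$}
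\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be an algebraically closed field of characteristic $p$ and let $f$ be an endomorphism of $\PP^n_K$ of degree at least $2$, separable or not. We show that $f$ has a Zariski dense orbit if and only if no iterate of $f$ is semiconjugate to a Frobenius map in dimension greater than $\trdeg K$. Here we assume that $\trdeg K\ge 2$, or that $\trdeg K=1$ and $f$ is defined over $\Fpbar$. This proves the conjecture of Ghioca and Saleh for these maps. The dense orbits come from curves with very positive normal bundle. To treat inseparable maps, whose critical scheme is all of $\PP^n$, we prove an analogue of the Dieudonn\'e--Manin theorem for arbitrary dominant rational self-maps.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an algebraically closed field of characteristic $p>0$, and write $\trdeg K$ for its transcendence degree over $\FF_p$. An endomorphism $f=[F_0:\ldots:F_n]$ of $\PP^n_K$ has \emph{degree} $d$ if the $F_i$ are forms of degree $d$ without a common zero. We ask whether some point of $\PP^n(K)$ has a Zariski dense orbit.

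The Frobenius map $[x_0^p:\ldots:x_n^p]$ shows that the answer can be no. It preserves every relation over $\FF_p$ among the coordinates of a point, so it has no dense orbit when $\trdeg K<n$. Any map that contains a large enough copy of Frobenius has the same defect. To measure this, let the \emph{Frobenius rank} $\kappa(f)$ be the largest number of rational functions $u_1,\ldots,u_\kappa$ on $\PP^n_K$, algebraically independent over $K$, such that
\[
u_i\circ f^m=u_i^Q\qquad(1\le i\le\kappa)
\]
for some $m\ge1$ and some power $Q>1$ of $p$.

Our goal is to show that there is no other obstruction. We work under the following hypothesis on the field.
\begin{equation}\tag{$*$}\label{hyp}
\text{Either $\trdeg K\ge2$, or $\trdeg K=1$ and the map is defined over $\Fpbar$.}
\end{equation}

\begin{thm}\label{main}
Let $n\ge1$, let $f$ be an endomorphism of $\PP^n_K$ of degree $d\ge2$, and assume \eqref{hyp}. Then some point of $\PP^n(K)$ has a Zariski dense orbit if and only if $\kappa(f)\le\trdeg K$.
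\end{thm}

Ghioca and Saleh conjectured the following trichotomy for a dominant rational self-map over a field $K\ne\Fpbar$; see \cite{GS1} and \cite[Conjecture 1.2]{GS3}. Either there is a dense orbit, or there is a nonconstant invariant rational function, or an iterate is semiconjugate to a power of Frobenius on a variety over a finite field of dimension greater than $\trdeg K$. The last alternative says exactly that $\kappa(f)>\trdeg K$. Theorem \ref{main} therefore proves their conjecture for all endomorphisms of $\PP^n$ of degree at least $2$, apart from the non-isotrivial maps over the single field $\overline{\FF_p(t)}$. We do not settle that case.

Much of the argument applies to any endomorphism $f$ of a projective variety that is \emph{polarized of degree} $d\ge2$, meaning that $f^*L\cong L^{d}$ for some ample $L$. For such maps we read \eqref{hyp} as including the variety and $L$. The next statement refers to certain rational numbers, the slopes of $f$, which are introduced below.

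\begin{thm}\label{polarized}
Let $f$ be a polarized endomorphism of degree $d$ of a projective variety over $K$, and assume \eqref{hyp}. If $\log_pd$ is not a slope of $f$, then $f$ has a Zariski dense orbit. In particular this is so whenever $d$ is not a power of $p$.
\end{thm}

\subsection{Slope theory}

Olechnowicz and Weinreich \cite{OW} study the critical scheme $C_f$ in all characteristics. They show that $f$ is inseparable exactly when $C_f=\PP^n$. They also point out that in dimension $n\ge2$ an inseparable map need not factor through Frobenius. For such maps the differential sees only some directions, and we need invariants that see the rest.

Let $f$ be a dominant rational self-map of a variety $X$ of dimension $n$ over $K$, and let $A=K(X)$. The \emph{exponents} of $f$ are the integers $0\le e_1(f)\le\ldots\le e_n(f)$ such that
\[
[A:A^{p^t}\cdot f^*A]=\prod_{i=1}^np^{\min(t,\,e_i(f))}\qquad(t\ge0).
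\]
For the map $(x_i)\mapsto(x_i^{p^{e_i}})$ they are the $e_i$, and they all vanish if and only if $f$ is separable. Exponents behave erratically under composition. This can be cured by a purely inseparable change of variables.

\begin{thm}\label{slopes}
Let $f$ be a dominant rational self-map of a variety $X$ of dimension $n$ over an algebraically closed field of characteristic $p$.
\begin{enumerate}[label=(\alph*)]
\item The limits $s_i=\lim_{m\to\infty}e_i(f^m)/m$ exist. We call them the \emph{slopes} of $f$.
\item The product of each slope with its multiplicity is an integer.
\item Let $b=n!$. There are a generically finite, purely inseparable, dominant rational map $Y\dashrightarrow X$ and a lift $g$ of $f^b$ to $Y$ such that $e_i(g^m)=mbs_i$ for all $i$ and all $m\ge1$.
\end{enumerate}
\end{thm}

For instance, if all the slopes are equal, then $g$ is a power of Frobenius followed by a separable map. This is the higher-dimensional substitute for the familiar factorization of self-maps of curves.

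\subsection{Proof structure}

We begin over $\Fpbar$, on the variety $Y$ of Theorem \ref{slopes}. Take a complete intersection curve $\Gamma$ of large degree through a periodic point, and suppose that the orbit of $\Gamma$ has closure $Z\ne Y$. The conormal spaces of $Z$ along $\Gamma$ lie in the conormal bundle of $\Gamma$. That bundle is very negative, so all their subspaces have large height.

On the other hand, Theorem \ref{slopes} lets us single out the conormal directions of least slope. One step along the orbit multiplies their height by $p^t$, where $t$ is that slope, up to a controlled error. It multiplies the height of the base point by the degree $D$ of $g$. If $p^t\ne D$, then following the orbit backward or forward bounds the height by a constant that does not depend on $Z$ or $\Gamma$. This is a contradiction. Hence $p^t=D$, and $g$ pulls the ideal of $Z$ back into its $D$-th Frobenius power. An argument with multiplicities carries this conclusion from $\Fpbar$ to larger fields.

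On $\PP^n$, flatness of Frobenius then shows that the equations of least degree of a thickening of $Z$ are preserved by the dynamics. This produces the functions counted by $\kappa(f)$.

\subsection{What else is known}

\subsubsection{Dense orbits}
In characteristic $0$ the problem goes back to Zhang \cite{Zhang}, Amerik--Campana \cite{AC} and Medvedev--Scanlon \cite{MS}; see \cite{XieSurf} for surfaces. A main tool there is $p$-adic interpolation of orbits, which is unavailable in characteristic $p$. Ghioca and Saleh proved their conjecture for tori \cite{GS1}, for split semiabelian varieties over $\Fpbar$ \cite{GS2}, and for group endomorphisms of $\mathbb G_a^n$ over $\Fpbar$ \cite{GS3}. Their proofs rely on the group structure.

Xie \cite{Xie} showed that a map without invariant functions acquires a dense orbit after a field extension of transcendence degree $\dim X$. He also treated automorphisms of projective surfaces, and endomorphisms whose first dynamical degree exceeds all the others. The latter condition fails on $\PP^n$ for $n\ge2$. He asks for the least transcendence degree that suffices \cite[Question 4.4]{Xie}. Theorem \ref{main} answers this for endomorphisms of $\PP^n$ over $\Fpbar$ of degree at least $2$.

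\subsubsection{Necessity of the hypotheses}
Over $\Fpbar$ every orbit is finite, so we need $\trdeg K\ge1$. The identity map shows that we need $d\ge2$. We expect the rest of \eqref{hyp} to be unnecessary. Our height estimate requires constant coefficients, and arranging this by reduction uses up one transcendental.

\subsubsection{Comparison to Willis and Chatzidakis--Hrushovski}
Theorem \ref{slopes} is modeled on the Dieudonn\'e--Manin classification \cite{Manin}. The exponents of a single extension go back to Pickert \cite{Pickert}, and the filtrations in Section \ref{sec:models} are those of an $F$-zip \cite{MW}. The key notion of a tidy lattice is taken from Willis \cite{Willis} and from Chatzidakis--Hrushovski \cite{CH}, who construct tidy generators for a single difference field extension. Lemma \ref{tidy} is a purely inseparable version of their result, with a short direct proof. What we add is the use of all Frobenius twists of $f$ at once, and a lattice that is tidy for all of them.

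\begin{q}
Does Theorem \ref{main} hold for non-isotrivial maps over $\overline{\FF_p(t)}$?
\end{q}

\begin{q}
Does Theorem \ref{main} hold for polarized endomorphisms of arbitrary projective varieties?
\end{q}

\subsection{Outline of paper}

Section \ref{sec:prelim} collects facts about fields, orbits and heights.

Section \ref{sec:slopes} proves Theorem \ref{slopes}. It is pure field theory.

Section \ref{sec:models} translates that theorem into geometry and defines saturated cycles.

Section \ref{sec:curves} contains the height argument over $\Fpbar$.

Section \ref{sec:lift} passes to larger fields and proves Theorem \ref{polarized}.

Section \ref{sec:frob} proves Theorem \ref{main} and gives examples.

\section{Preliminaries}\label{sec:prelim}

Throughout, $k$ is an algebraically closed field of characteristic $p$, and varieties are integral. A \emph{geometric point} is a point with values in an algebraically closed extension of the base field.

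\subsection{Facts about fields}

If $E$ is finitely generated of transcendence degree $n$ over $k$, then $[E:E^p]=p^n$ and $\dim\Omega_{E/k}=n$. If $E/A$ is finite, then $[E:AE^p]=p^{\dim\Omega_{E/A}}$. This number exceeds $1$ when $E/A$ is purely inseparable and nontrivial. If $E/A$ is finite and separable, then $E^{1/p}=EA^{1/p}$.

\subsection{Facts about orbits}

Let $g$ be a polarized endomorphism of degree $D$ of a projective variety $Y$ over $k$. Then $g$ is finite, and it has degree $D^r$ on every invariant subvariety of dimension $r$. A \emph{cycle} is a closed subset whose irreducible components are permuted cyclically by $g$.

Let $y_0$ be a geometric point and let $y_j=g^j(y_0)$. The closures in $Y$ of the sets $\{y_j:j\ge J\}$ stabilize as $J\to\infty$. We call the stable value $Z$ the \emph{limit set} of $y_0$ over $k$. Since $g(Z)=Z$, the components of $Z$ are permuted. They form a single cycle, because a tail of the orbit is dense in $Z$.

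\begin{lem}\label{backward}
Suppose that the orbit extends to a sequence $(y_j)_{j\in\ZZ}$ in $Z$ with $g(y_j)=y_{j+1}$. Then every nonempty open subset of $Z$ contains $y_j$ for arbitrarily large positive $j$ and for arbitrarily large negative $j$.
\end{lem}

\begin{proof}
The first claim is the definition of $Z$. The closures of $\{y_j:j\le-J\}$ stabilize to a set $Z^-\subseteq Z$ with $g(Z^-)=Z^-$. This set contains every $y_j$, so it equals $Z$.
\end{proof}

\begin{lem}\label{basechange}
Let $\KK$ be an algebraically closed extension of $k$ of transcendence degree $1$, and let $y_0\in Y(\KK)$ have limit set $Z$ over $k$. Then its limit set over $\KK$ is $Z_\KK$.
\end{lem}

\begin{proof}
Let $H$ be a component of the limit set over $\KK$, with $\dim H=r$ and $g^m(H)=H$. The closure $Z'$ of its image in $Y$ is a component of $Z$. Suppose that $H\ne Z'_\KK$. Spread $H$ out to a variety $\mathcal H\subset Z'\times S$, where $S$ is a curve over $k$. Then $\dim Z'=r+1$ and $\mathcal H\to Z'$ is generically finite. So the degree $D^{mr}$ of $g^m\times\mathrm{id}$ on $\mathcal H$ equals the degree $D^{m(r+1)}$ of $g^m$ on $Z'$, which is absurd.
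\end{proof}

\begin{lem}\label{periodic}
If $k=\Fpbar$, then every dense open set $U\subseteq Y$ contains the whole orbit of some periodic point.
\end{lem}

\begin{proof}
This argument is from \cite{Fakhruddin}. Let $Y$, $g$ and $U$ be defined over $\FF_q$, with Frobenius map $\Phi$. By a theorem of Hrushovski \cite{Hrushovski,Varshavsky}, the points $o$ such that $g(o)=\Phi^m(o)$ for some $m$ are Zariski dense. Choose one in $U$. Then $g^j(o)=\Phi^{mj}(o)$ for all $j$.
\end{proof}

\subsection{Heights}\label{sec:heights}

Let $\Gamma$ be a smooth projective curve over $k$, and let $\KK=\overline{k(\Gamma)}$. A point $y\in Y(\KK)$ is a morphism $\Gamma'\to Y$ from a finite cover of $\Gamma$. Its height is $h(y)=\deg(y^*L)/\deg(\Gamma'/\Gamma)$. If $g^*L\cong L^D$, then $h(g(y))=Dh(y)$ exactly.

Points of projective space have heights relative to $\cO(1)$. If a map $\psi$ from a subvariety of $Y$ to projective space is given by sections of $L^N$, then $h(\psi(y))\le Nh(y)$ wherever these sections do not all vanish.

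The height $h(c)$ of a subspace $c\subseteq\KK^n$ is that of its Pl\"ucker point. Equivalently, it is minus the normalized degree of the subbundle of $\cO_{\Gamma'}^n$ with generic fiber $c$. For a power $q$ of $p$, let $c^{(q)}$ be obtained by raising coordinates to the $q$-th power. Then
\begin{equation}\label{eq:heights}
h(c^{(q)})=q\,h(c),\qquad h(Mc)\le h(c)+n\,h(M).
\end{equation}
Here $M$ is any $n$-by-$n$ matrix that is injective on $c$, and $h(M)$ is the height of the point $[1:M_{11}:\ldots:M_{nn}]$.

\section{Slopes}\label{sec:slopes}

Let $f$ be a dominant rational self-map of a variety $X$ of dimension $n$ over $k$. Let $\FF$ be the perfect closure of $k(X)$. It has two commuting endomorphisms, $\sigma=f^*$ and the automorphism $\varphi(u)=u^p$.

In this section a \emph{subfield} of $\FF$ is always finitely generated of transcendence degree $n$ over $k$. A \emph{lattice} is a subfield whose perfect closure is $\FF$. For a subfield $E$, let $\Omega(E)=\Omega_{E/k}\otimes_E\FF$, with dual $T(E)=\Der_k(E,\FF)$. Put
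\[
\delta(B,B')=\log_p[BB':B].
\]
This number can only decrease when $B$ is enlarged. It is unchanged when $\sigma$ or $\varphi^{\pm1}$ is applied to both arguments. Consequently
\begin{equation}\label{eq:triangle}
\delta(B,B'')\le\delta(B,B'B'')\le\delta(B,B')+\delta(B',B'').
\end{equation}

\subsection{Exponents}

\begin{lem}\label{exponents}
Let $A$ be a lattice and $B$ a subfield. For $t\in\ZZ$, let $C_t=A\cdot\varphi^{-t}B$ and let $\cK_t$ be the kernel of $\Omega(A)\to\Omega(C_t)$.
\begin{enumerate}[label=(\alph*)]
\item There are integers $e_1\le\ldots\le e_n$, the \emph{exponents} of $(A,B)$, such that
\[
\dim\cK_t=\#\{i:e_i<t\},\qquad\delta(A,\varphi^{-t}B)=\sum_i\max(0,t-e_i).
\]
\item $\cK_{t+1}$ is the preimage in $\Omega(A)$ of the image of $\Omega(\varphi^{-t}B)\to\Omega(C_t)$.
\item If $B\subseteq A$, then $e_i\ge0$, and $p^{e_1+\ldots+e_n}$ is the inseparable degree of $A/B$.
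\end{enumerate}
\end{lem}

\begin{proof}
We have $C_{t-1}=AC_t^p$, so
\[
\log_p[C_t:C_{t-1}]=\dim\Omega_{C_t/A}=\dim\cK_t.
\]
The spaces $\cK_t$ increase with $t$. For $t\ll0$ we have $C_t=A$. For $t\gg0$ the extension $C_t/\varphi^{-t}B$ is separable, so $C_{t+1}=C_t^{1/p}$ and $\cK_{t+1}=\Omega(A)$. This proves (a).

For (b), write $C=C_t$ and $B'=\varphi^{-t}B$. Elements of $B'$ are $p$-th powers in $C_{t+1}$, so the image of $\Omega(B')$ lies in the kernel of $\Omega(C)\to\Omega(C_{t+1})$. That kernel has dimension
\[
\log_p[C_{t+1}:C]=\log_p[C^pB':C^p]=n-\dim\Omega_{C/B'},
\]
which is also the dimension of the image.

For (c), the exponents are nonnegative because $C_0=A$. For $t\gg0$, compute the inseparable degree of $C_t/B$ through $A$ and through $\varphi^{-t}B$. The second computation gives $p^{nt}$.
\end{proof}

The exponents of $(k(X),\sigma k(X))$ are the $e_i(f)$ of the Introduction, as one sees by applying $\varphi^t$.

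\begin{proof}[Proof of Theorem \ref{slopes}(a)]
Fix a lattice $A$ and put $h_m(t)=\delta(A,\varphi^{-t}\sigma^mA)$. By \eqref{eq:triangle},
\[
h_{m+m'}(t+t')\le h_m(t)+h_{m'}(t').
\]
The sum of the $j$ smallest exponents of $(A,\sigma^mA)$ is $\max_t(jt-h_m(t))$. It is therefore superadditive in $m$. Changing $A$ changes $h_m$ by a bounded amount, again by \eqref{eq:triangle}. For $A=k(X)$ the sum is $O(m)$, by Lemma \ref{exponents}(c). So the limits exist by Fekete's lemma, and they can be computed with any lattice.
\end{proof}

Put $H(\lambda)=\sum_i\max(0,\lambda-s_i)$. For $\tau=\sigma^b\varphi^{-a}$ with $b\ge1$, and for any lattice $A$, subadditivity gives
\begin{equation}\label{eq:limit}
\delta(A,\tau A)\ge\lim_{m\to\infty}\frac{\delta(A,\tau^mA)}m=bH(a/b).
\end{equation}

\subsection{Tidy lattices}

Fix $\tau=\sigma^b\varphi^{-a}$. For a lattice $A$, write $A_j=\tau^jA$ and $A_{[0,m]}=A_0A_1\cdots A_m$. The integers
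\[
\iota_m=\delta(A_{[0,m]},A_{m+1})=\delta(A_{[0,m]},\tau A_{[0,m]})
\]
are nonincreasing, since $\iota_{m+1}\le\delta(\tau A_{[0,m]},A_{m+2})=\iota_m$. Let $\ell(\tau)$ be their eventual value, so that
\begin{equation}\label{eq:window}
\delta(A,A_{[0,m]})=m\,\ell(\tau)+O(1).
\end{equation}
The number $\ell(\tau)$ does not depend on $A$. Indeed, if $A'\subseteq\varphi^{-c}A$, then $A'_{[0,m]}$ lies in $\varphi^{-c}A_{[0,m]}$, which has degree $p^{nc}$ over $A_{[0,m]}$.

Every lattice satisfies $\delta(A,\tau A)\ge\ell(\tau)$. We call $A$ \emph{tidy} for $\tau$ if equality holds. Tidy lattices exist, since $A_{[0,m]}$ is tidy for large $m$.

A \emph{chain} of length $m$ is a tuple $(v_0,\ldots,v_m)$ with $v_j\in T(A_j)$, such that each pair $v_j,v_{j+1}$ extends to a derivation of $A_jA_{j+1}$.

\begin{lem}\label{tidy}
Let $A$ be tidy for $\tau$. Then $T(A_{[0,m]})$ is the space of chains of length $m$, and $A_{[0,m]}=A_0A_m$. Moreover $\ell(\tau)=bH(a/b)$.
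\end{lem}

\begin{proof}
All the $\iota_m$ equal $\ell(\tau)$. Comparing degrees, we get
\[
A_{[0,m+1]}=A_{[0,m]}\otimes_{A_m}A_mA_{m+1}.
\]
The first claim follows by induction. In particular, the chains of any given length form a space of dimension $n$.

Suppose that $A_{[0,m]}\ne A_0A_m$. The extension is purely inseparable, so there is a nonzero chain with $v_0=v_m=0$. Conjugate it by $1,\tau^m,\ldots,\tau^{nm}$ and extend the results by zero. We obtain $n+1$ chains of length $(n+1)m$ with disjoint supports. They are independent, which is impossible.

Thus $\delta(A,\tau^mA)=m\,\ell(\tau)$, and the last claim follows from \eqref{eq:limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slopes}(b)]
Suppose that $s_j<s_{j+1}$, where $s_{n+1}=\infty$. For every large $b$ there is an integer $a$ with $s_j<a/b<s_{j+1}$. By Lemma \ref{tidy}, the number $bH(a/b)=ja-b(s_1+\ldots+s_j)$ is an integer. Taking two consecutive values of $b$ shows that $s_1+\ldots+s_j\in\ZZ$.
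\end{proof}

\begin{proof}[Proof of Theorem \ref{slopes}(c)]
Replace $f$ by $f^{n!}$, so that the slopes are integers. Let $\lambda_1<\ldots<\lambda_r$ be the distinct slopes, and put $\tau_i=\sigma\varphi^{-\lambda_i}$. We first find a lattice that is tidy for all the $\tau_i$.

Let $A=k(X)$. For $M\in\NN^r$, let $A(M)$ be the compositum of the fields $\tau_1^{m_1}\cdots\tau_r^{m_r}A$ with $0\le m_i\le M_i$. Put
\[
\Delta(M)=\delta(A,A(M))-\sum_iM_i\,\ell(\tau_i)\in\ZZ.
\]
Raising $M_i$ by one increases $\Delta$ by $\delta(A(M),\tau_iA(M))-\ell(\tau_i)$, which is nonnegative.

We claim that $\Delta$ is bounded above. Among the fields $\tau_1^{m_1}\cdots\tau_r^{m_r}A$ with $\sum m_i$ fixed, one contains all the others. It is obtained by using $\tau_r$ as often as possible, then $\tau_{r-1}$, and so on. So $A(M)$ is the compositum of the fields met by starting from $A$, applying $\tau_r$ exactly $M_r$ times, then $\tau_{r-1}$ exactly $M_{r-1}$ times, and so on. Applying \eqref{eq:triangle} and \eqref{eq:window} to the $r$ segments of this path proves the claim.

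At a maximum of $\Delta$, the lattice $A(M)$ is tidy for every $\tau_i$. Rename it $A$. Lemma \ref{tidy} gives $h_m(m\lambda_i)=mH(\lambda_i)$, and \eqref{eq:limit} gives $h_m(t)\ge mH(t/m)$ for all $t\in\ZZ$. The function $h_m$ is convex, with increments between $0$ and $n$, and it agrees with $mH(t/m)$ at every corner of the latter. So the two functions coincide. In other words, $(A,\sigma^mA)$ has exponents $ms_i$.

Finally $h_1(0)=0$, so $\sigma A\subseteq A$. Take for $Y$ any variety with function field $A$.
\end{proof}

\subsection{Splitting}

Keep the lattice $A$ and the iterate $\sigma$ of the last proof. Let $t\in\ZZ$ and $\tau=\sigma\varphi^{-t}$. Then $A$ is tidy for $\tau$, because $h_1(t)=H(t)$. For $\omega\in\Omega(A_j)$ and $\xi\in\Omega(A_{j+1})$, write $\omega\sim\xi$ if they have the same image in $\Omega(A_jA_{j+1})$. Define four subspaces of $\Omega(A_1)$:
\begin{align*}
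\cK&=\{\omega:\omega\sim0\},&\cK'&=\{\omega:\omega\sim\xi\text{ for some }\xi\},\\
\cP'&=\{\xi:0\sim\xi\},&\cP&=\{\xi:\omega\sim\xi\text{ for some }\omega\}.
\end{align*}

\begin{lem}\label{splitting}
We have $\Omega(A_1)=\cK\oplus\cP=\cK'\oplus\cP'$.
\end{lem}

\begin{proof}
Let $\nu^-$ and $\nu^+$ be the numbers of slopes less than $t$ and greater than $t$. Apply Lemma \ref{exponents}(a),(b) to the pair $(A,\sigma^mA)$ at the index $mt$. It shows that the derivations of $A_0A_m$ vanishing on $A_0$ form a space of dimension $\nu^-$. Those vanishing on $A_m$ form a space of dimension $\nu^+$.

By Lemma \ref{tidy}, the chains $(0,v_1,v_2)$ therefore form a space of dimension $\nu^-$. So do the chains $(0,0,v_2)$. Hence $v_1=0$ in every chain $(0,v_1,v_2)$. In the same way, $v_1=0$ in every chain $(v_0,v_1,0)$.

The annihilator of $\cK$ consists of the $v_1$ that occur in a chain $(v_1,v_2)$, and it has dimension $n-\nu^-$. The annihilator of $\cP$ consists of the $v_1$ such that $(0,v_1)$ is a chain, and it has dimension $\nu^-$. We have just seen that these spaces meet trivially, so they are complementary. The second decomposition is symmetric.
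\end{proof}

\section{Split models}\label{sec:models}

Let $Y$ be a normal projective variety of dimension $n$ over $k$. Let $g$ be an endomorphism with $g^*L\cong L^D$, where $L$ is ample and $D\ge2$. For $t\ge0$ and $q=p^t$, let $Y^{(q)}$ be the Frobenius twist of $Y$. Let $W_t$ be the image of
\[
Y\to Y^{(q)}\times Y,\qquad y\mapsto(y^{(q)},g(y)),
\]
with projections $\pi$ and $\pi'$. The map $\pi$ is finite and radicial.

Write $\Omega_y$ for the cotangent space at a geometric point $y$. For $\omega\in\Omega_y$ and $\xi\in\Omega_{g(y)}$, we write
\[
\omega\sim_t\xi\quad\text{if}\quad\pi^*\omega^{(q)}=\pi'^*\xi\ \text{ at the point }(y^{(q)},g(y))\text{ of }W_t.
\]
Put
\begin{align*}
\cK_t(y)&=\{\omega\in\Omega_y:\omega\sim_t0\},\\
\cP_t(y)&=\{\xi\in\Omega_{g(y)}:\omega\sim_t\xi\text{ for some }\omega\},\\
\cP'_t(y)&=\{\xi\in\Omega_{g(y)}:0\sim_t\xi\}.
\end{align*}

\begin{defn}\label{splitmodel}
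A \emph{split model} with slopes $0\le t_1\le\ldots\le t_n$ in $\ZZ$ consists of $(Y,L,g)$ as above and a dense open set $U\subseteq Y$. We require the following for every geometric point $y$ of $U$.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $Y$ is smooth at $y$ and $g(y)$, and $W_t$ is smooth at the image of $y$ for $t\le t_n+1$. Near $y$, the map $g$ is a finite radicial morphism followed by an \'etale one.
\item\label{S2} For $t\le t_n+1$ we have $\dim\cK_t(y)=\#\{i:t_i<t\}$. For $t\le t_n$ we have $\cK_{t+1}(y)=\{\omega:\omega\sim_t\xi\text{ for some }\xi\}$.
\item\label{S3} If $g(y)\in U$ and $t\le t_n$, then
\[
\Omega_{g(y)}=\cK_t(g(y))\oplus\cP_t(y)=\cK_{t+1}(g(y))\oplus\cP'_t(y).
\]
\end{enumerate}
\end{defn}

\begin{propn}\label{exists}
Let $f$ be a polarized endomorphism of $X$ of degree $d$ with slopes $s_i$, and let $b=n!$. There are a split model with $D=d^b$ and $t_i=bs_i$, and a finite, surjective, purely inseparable morphism $\rho:Y\to X$, such that $\rho g=f^b\rho$.
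\end{propn}

\begin{proof}
Let $Y$ be the normalization of $X$ in the lattice $A$ of Theorem \ref{slopes}(c). Since $\sigma^bA\subseteq A$, the map $f^b$ lifts to $Y$, and the polarization pulls back. The function field of $W_t$ is $\varphi^t(A\cdot\varphi^{-t}\sigma^bA)$. So Lemmas \ref{exponents} and \ref{splitting} give \ref{S2} and \ref{S3} at the generic point. They persist on an open set where the finitely many bundle maps involved have constant rank. Condition \ref{S1} also holds on a dense open set.
\end{proof}

\subsection{The part of slope $t$}

Fix $t\le t_n$, and put $\cE(y)=\cK_{t+1}(g(y))\cap\cP_t(y)\subseteq\Omega_{g(y)}$.

\begin{lem}\label{core}
Suppose that $y,g(y),g^2(y)\in U$. For each $\omega\in\cE(y)$ there is a unique $\xi\in\cE(g(y))$ with $\omega\sim_t\xi$. The resulting map $\Theta_y:\cE(y)\to\cE(g(y))$ is a semilinear bijection.
\end{lem}

\begin{proof}
By \ref{S2}, the $\xi$ related to $\omega$ form a coset of $\cP'_t(g(y))$ in $\cP_t(g(y))$. By \ref{S3}, exactly one of them lies in $\cK_{t+1}(g^2(y))$. If it is zero, then $\omega\in\cK_t(g(y))\cap\cP_t(y)=0$. Both spaces have dimension $\dim\cK_{t+1}-\dim\cK_t$, so $\Theta_y$ is bijective.
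\end{proof}

We always shrink $U$ so that two further conditions hold. First, $U=\{\theta\ne0\}$ for a section $\theta$ of some power $L^e$, and there are sections $\theta_i$ of $L^e$ such that the $z_i=\theta_i/\theta$ are \'etale coordinates on $U$. We use the $dz_i$ to write covectors as columns. Second, for each $t\le t_n$ there are matrices $M$ and $M'$ over the perfect closure of $\cO(U)$ such that
\begin{equation}\label{eq:matrices}
\Theta_y(\omega)=M(y)\,\omega^{(q)},\qquad\omega^{(q)}=M'(y)\,\Theta_y(\omega)\qquad(\omega\in\cE(y)).
\end{equation}
This is possible because $\Theta_y$ is built from finitely many bundle maps and Frobenius twists.

\subsection{Saturated cycles}

Let $Z$ be a cycle of dimension $r$ whose components $Z_i$ all meet $U$, numbered so that $g(Z_i)=Z_{i+1}$.

\begin{defn}
For $t\le t_n+1$, the cycle $Z$ is \emph{$t$-saturated} if, at the geometric generic point of each $Z_i$, the conormal space of $Z_i$ meets $\cK_t$ trivially.
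\end{defn}

Every such cycle is $0$-saturated, and only $Y$ itself is $(t_n+1)$-saturated. By the Jacobian criterion, $Z$ is $t$-saturated if and only if each scheme $\pi^{-1}(Z_i^{(q)})\subseteq W_t$ is generically reduced. In that case, let $\mathfrak m_i$ be the maximal ideal of $\cO_{Y,Z_i}$. The $q$-th powers of its elements generate the maximal ideal of $W_t$ at the image of $Z_i$. Hence
\begin{equation}\label{eq:frobpower}
g^*\mathfrak m_{i+1}\subseteq\mathfrak m_i^{[q]},
\end{equation}
where $\mathfrak m^{[q]}$ denotes the ideal generated by $q$-th powers of elements of $\mathfrak m$.

We need a version of this at points where $Z$ may be singular. Let $o\in U(k)$ and $\hO=\hO_{Y,o}$. A \emph{branch} of $Z$ at $o$ is a prime of $\hO$ that is minimal over the ideal of $Z$. The completed local ring $\hW$ of $W_t$ at the image of $o$ is the subring of $\hO$ generated by $\hO^q$ and $g^*\hO_{Y,g(o)}$.

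\begin{lem}\label{branch}
Let $I$ be a branch at $o$ of a $t$-saturated cycle. Then the ideal $I\cap\hW$ of $\hW$ is generated by $I^{(q)}=\{u^q:u\in I\}$.
\end{lem}

\begin{proof}
The prime $\mathfrak q=I\cap\hW$ has height $n-r$, and it is the only prime of $\hW$ over the prime $I^{(q)}$ of $\hO^q$. Say that $I$ is a branch of $Z_i$. By saturation, there are $u_1,\ldots,u_{n-r}\in\cO_{Y,o}$ vanishing on $Z_i$ such that some maximal minor of the Jacobian matrix of the $u_j^q$ on $W_t$ does not vanish identically on the image of $Z_i$. This minor is not in $\mathfrak q$. So the $u_j^q$ generate $\mathfrak q\hW_{\mathfrak q}$.

The ring $\hW$ is flat over $\hO^q$, since the extension is finite and both rings are regular. Therefore $\hW/I^{(q)}\hW$ is torsion-free over $\hO^q/I^{(q)}$. It embeds in its generic fiber, which we have just shown to be a field. So $I^{(q)}\hW$ is prime, and it equals $\mathfrak q$.
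\end{proof}

\section{The curves}\label{sec:curves}

In this section $k=\Fpbar$, and $(Y,L,g,U)$ is a split model over $k$. By Lemma \ref{periodic}, there is a periodic point $o$ whose orbit lies in $U$. An \emph{$a$-curve} is a smooth irreducible curve in the smooth locus of $Y$ that passes through such a point $o$ and is the scheme-theoretic intersection of $n-1$ divisors in $|L^a|$. Since $Y$ is normal, Bertini's theorems provide $a$-curves for all large $a$. We may also require them to pass through a second given point of $U$.

\begin{thm}\label{curves}
For all sufficiently large $a$, the following holds. Let $Z$ be the limit set of the generic point of an $a$-curve $\Gamma$. Then either $Z=Y$, or $D=p^t$ for some slope $t$ of the model and $Z$ is $t$-saturated.
\end{thm}

\begin{proof}
Each $g^j(\Gamma)$ passes through $g^j(o)$, so every component of $Z$ meets $U$. Assume that $Z\ne Y$, and let $r=\dim Z$. Let $t\le t_n$ be maximal such that $Z$ is $t$-saturated, and put $q=p^t$. At the generic point of some component $Z_*$, the conormal space meets $\cK_{t+1}$ in dimension $\gamma>0$. In particular $\cK_{t+1}\ne\cK_t$, so $t$ is a slope. We assume that $q\ne D$, and we bound $a$ in terms of the model alone.

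\emph{Step 1: a two-sided orbit.} Let $(o_j)_{j\in\ZZ}$ be the periodic sequence with $o_0=o$ and $g(o_j)=o_{j+1}$, and put $\hO_j=\hO_{Y,o_j}$. By \ref{S1}, each map $g^*:\hO_{j+1}\to\hO_j$ is a finite purely inseparable extension.

Write $\hO_{\Gamma,o}=k[[\varepsilon]]$. Let $\widehat\KK$ be an algebraic closure of $k((\varepsilon))$, and let $\KK=\overline{k(\Gamma)}\subset\widehat\KK$. Restriction to $\Gamma$ gives a homomorphism $y_0:\hO_0\to\widehat\KK$. Since $\widehat\KK$ is perfect, there are unique homomorphisms $y_j:\hO_j\to\widehat\KK$, for $j\in\ZZ$, with $y_{j+1}=y_j\circ g^*$. They define points of $U$ with $g(y_j)=y_{j+1}$. These points lie in $U(\KK)$ because $g$ is finite, and
\[
h(y_j)=D^jh(y_0),\qquad h(y_0)=\deg L|_\Gamma>0.
\]

The maps $\Spec\hO_j\to\Spec\hO_{j+1}$ are homeomorphisms, and they take branches of $Z$ to branches of $Z$. So they permute the finitely many branches of $Z$ at the points $o_j$. For large $j$, the kernel of $y_j$ contains a branch. Transporting this branch in both directions, we get branches $I_j\subseteq\ker y_j$ for all $j\in\ZZ$, with $g^*I_{j+1}\subseteq I_j$. In particular every $y_j$ lies in $Z$.

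\emph{Step 2: conormal spaces.} Let $\cN_j\subseteq\Omega_{y_j}=\widehat\KK^n$ be the span of the differentials at $y_j$ of the elements of $I_j$. Its dimension is at most the height $n-r$ of $I_j$. So if $y_j$ is a smooth point of $Z$, then $\cN_j$ is the conormal space of $Z$ there.

Let $u\in I_{j+1}$. By Lemma \ref{branch}, we can write $g^*u=\sum w_iu_i^q$ with $w_i\in\hW$ and $u_i\in I_j$. Differentiate on $W_t$ and evaluate at $y_j$, where the $u_i$ vanish. This gives
\begin{equation}\label{eq:transport}
\text{for each $\xi\in\cN_{j+1}$ there is $\omega\in\cN_j$ with $\omega\sim_t\xi$.}
\end{equation}
Thus $\cN_j\subseteq\cP_t(y_{j-1})$ for all $j$, and
\[
c_j:=\cN_j\cap\cK_{t+1}(y_j)\subseteq\cE(y_{j-1}).
\]
Any $\omega$ as in \eqref{eq:transport} lies in $c_j$, by \ref{S2}. Hence $c_{j+1}\subseteq\Theta_{y_{j-1}}(c_j)$, and $\dim c_j$ is nonincreasing in $j$.

There is a dense open set $Z^\circ\subseteq Z_*\cap U$, contained in the smooth locus of $Z$, on which the conormal space meets $\cK_{t+1}$ in dimension $\gamma$. A Frobenius twist of this intersection defines a rational map from $Z_*$ to a Grassmannian. So, after shrinking $Z^\circ$, there is a constant $C_Z$ such that
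\begin{equation}\label{eq:far}
y_j\in Z^\circ\quad\Longrightarrow\quad\dim c_j=\gamma,\ \ c_j\text{ is defined over }\KK,\ \ h(c_j)\le C_Z\,h(y_j).
\end{equation}
By Lemma \ref{backward}, this applies for arbitrarily large $j$ of either sign. Therefore $\dim c_j=\gamma$ and $c_{j+1}=\Theta_{y_{j-1}}(c_j)$ for every $j$. It follows that every $c_j$ is defined over $\KK$.

\emph{Step 3: an upper bound.} By \eqref{eq:heights} and \eqref{eq:matrices}, there is a constant $C$, depending only on the model, such that
\[
|h(c_{j+1})-q\,h(c_j)|\le C\,h(y_j)\qquad(j\in\ZZ).
\]
Put $\eta_j=q^{-j}h(c_j)/h(y_0)$. Then $|\eta_{j+1}-\eta_j|\le C(D/q)^j$. By \eqref{eq:far}, we also have $\eta_j\le C_Z(D/q)^j$ whenever $y_j\in Z^\circ$.

Let $j$ run through such indices, tending to $-\infty$ if $q<D$ and to $+\infty$ if $q>D$. In either case $\eta_j\to0$. Summing a geometric series, we obtain
\begin{equation}\label{eq:upper}
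h(c_0)\le C'h(y_0).
\end{equation}
The constant $C_Z$ has disappeared. As there are only finitely many possible values of $t$, the constant $C'$ depends only on the model.

\emph{Step 4: a lower bound.} The elements of $I_0$ vanish along the arc $y_0$. So $c_0$ lies in the generic fiber of the conormal bundle of $\Gamma$. That bundle is a subbundle of $\Omega_Y|_\Gamma$ isomorphic to $(L^{-a})^{\oplus(n-1)}|_\Gamma$.

The twisted forms $\theta^2dz_i$ are regular on the smooth locus of $Y$, and they define a generically bijective map $(L^{-2e})^{\oplus n}|_\Gamma\to\Omega_Y|_\Gamma$. Pass to a cover of $\Gamma$ over which $c_0$ is defined. The subbundle of $(L^{-2e})^{\oplus n}$ with generic fiber $c_0$ has normalized degree $-2e\gamma h(y_0)-h(c_0)$. It maps injectively into $(L^{-a})^{\oplus(n-1)}$, so this degree is at most $-a\gamma h(y_0)$. Thus
\[
h(c_0)\ge\gamma(a-2e)\,h(y_0).
\]
For $a>2e+C'$ this contradicts \eqref{eq:upper}.
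\end{proof}

\section{From finite fields to larger fields}\label{sec:lift}

Let $(Y,L,g,U)$ be a split model over $K$, where $2\le\trdeg K<\infty$, and put $k=\Fpbar$.

The conditions of Definition \ref{splitmodel} concern finitely many morphisms and the ranks of finitely many bundle maps. So the model spreads out over a smooth $k$-subalgebra $\Lambda\subset K$, with $K$ algebraic over its fraction field. After localizing $\Lambda$, every geometric fiber is a split model with the same slopes, the schemes $W_t$ spread out compatibly with passage to fibers, and $\pi$ is flat over $U^{(q)}$.

Fix a closed point of $\Spec\Lambda$, and let $\widetilde Y$ be the fiber over it. Order of vanishing at this point is a discrete valuation. Extend it to $K$. The residue field $\widetilde K$ is algebraically closed, of transcendence degree $\trdeg K-1\ge1$. The reduction of $Y$ is $\widetilde Y\otimes_k\widetilde K$, so it has constant coefficients.

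Choose an $a$-curve $\Gamma\subseteq\widetilde Y$ with $a$ large, and embed $k(\Gamma)$ in $\widetilde K$ over $k$. The generic point of $\Gamma$ becomes a point $\tilde x\in\widetilde Y(\widetilde K)$. Let
\[
\mathcal B=\{x\in Y(K):x\text{ reduces to }\tilde x\}.
\]
Since $\tilde x$ is a smooth point, $\mathcal B$ is nonempty and open in the valuation topology. In particular it is Zariski dense. The orbit of every point of $\mathcal B$ stays in $U$.

\begin{propn}\label{lift}
Let $x\in\mathcal B$ have limit set $Z$ over $K$. Then either $Z=Y$, or $D=p^t$ for some slope $t$ of the model and $Z$ is $t$-saturated.
\end{propn}

\begin{proof}
Let $S$ be the limit set of $\tilde x$ over $\widetilde K$. It is contained in the specialization of $Z$. By Lemma \ref{basechange}, it is the base change of the limit set in Theorem \ref{curves}. If $S$ is the whole special fiber, then $Z=Y$. So we may assume that $D=q=p^t$ for a slope $t$, and that $S$ is $t$-saturated.

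Write $W=W_t$, and form the fiber product
\[
V_m=W^{(q^{m-1})}\times_{Y^{(q^{m-1})}}W^{(q^{m-2})}\times\cdots\times_{Y^{(q)}}W
\]
over the valuation ring. The first projection $\pi_m:V_m\to Y^{(q^m)}$ is finite and radicial. It is flat of degree $(\deg\pi)^m$ over the twist of the open set $U\cap g^{-1}U\cap\ldots\cap g^{-m}U$. For a subvariety $E$ of either fiber that meets this open set, let $\mu_m(E)$ be the multiplicity of the scheme $\pi_m^{-1}(E^{(q^m)})$ at its generic point. We establish three facts.

(i) \emph{If $Z$ is not $t$-saturated, then $\mu_m(Z_i)\to\infty$ for every component $Z_i$.} The reduced preimage of $Z_i$ has degree $(\deg\pi)^m/\mu_m(Z_i)$ over $Z_i^{(q^m)}$. This degree is at most the product of the corresponding one-step degrees for $Z_i,\ldots,Z_{i+m-1}$. Hence
\[
\mu_m(Z_i)\ge\mu_1(Z_i)\cdots\mu_1(Z_{i+m-1}).
\]
The factors are periodic, and at least one exceeds $1$.

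(ii) \emph{For every component $S_0$ of $S$, we have $\mu_m(S_0)=1$.} We work at the geometric generic point of $S_0$ and suppress Frobenius twists. The tangent space of $V_m$ consists of the chains $(v_0,\ldots,v_m)$ whose consecutive pairs are tangent to $W$. A chain can be prolonged if and only if $v_m$ annihilates $\cK_t$. The chains $(0,\ldots,0,v_m)$ are those in which $v_m$ annihilates $\cP_t$.

By \ref{S3}, these two annihilators are complementary. So for $m\ge1$, every chain can be prolonged after a unique change of its last entry. By induction, the tangent space of $V_m$ has dimension $n$, and its projection to $v_0$ has image $\cK_t^\perp$. By saturation, $\cK_t^\perp$ is transverse to $S_0$. Thus the preimage of $S_0$ is generically smooth.

(iii) \emph{For some component $Z_i$, the numbers $\mu_m(Z_i)$ are bounded.} Choose $Z_i$ and a component $E$ of its specialization such that $E\supseteq S_0$. Let $\nu$ be the multiplicity of $E$ in that specialization. Specialization of algebraic cycles commutes with flat pullback \cite[\S20.3]{Fulton}. Comparing coefficients at the preimage of $E$, we find that $\mu_m(Z_i)$ divides $\nu\,\mu_m(E)$.

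Now consider the map from the local ring of $E$ at $S_0$ to that of $\pi_m^{-1}(E)$ at the preimage of $S_0$. It is flat, and by (ii) its closed fiber is a field. So the two rings have the same Hilbert--Samuel multiplicity. The multiplicity of the second is at least $\mu_m(E)$, by the additivity formula. Therefore $\mu_m(Z_i)\le\nu\operatorname{mult}_{S_0}E$ for all $m$.

Facts (i) and (iii) show that $Z$ is $t$-saturated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{polarized}]
Take the split model of Proposition \ref{exists}. By hypothesis, $D\ne p^{t_i}$ for all $i$. It suffices to find a dense orbit of $g$, since its image in $X$ lies in an orbit of $f$.

If $\trdeg K=1$, construct the model over $\Fpbar$, and identify $K$ with $\overline{k(\Gamma)}$ for an $a$-curve $\Gamma$. The generic point of $\Gamma$ has a dense orbit, by Theorem \ref{curves} and Lemma \ref{basechange}. If $\trdeg K\ge2$, we may assume that it is finite, because density is preserved by field extension. Then any point of $\mathcal B$ has a dense orbit, by Proposition \ref{lift}.

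For the last assertion, recall that slopes are rational, while $\log_pd$ is irrational unless $d$ is a power of $p$.
\end{proof}

\section{Frobenius factors}\label{sec:frob}

Let $f$ be an endomorphism of $\PP^n$ of degree $d\ge2$ over an algebraically closed field $k$, with the split model of Proposition \ref{exists}. Here $\rho:Y\to\PP^n$ is a homeomorphism. Let $G$ be a tuple of forms of degree $D$ defining $f^b$. When $D$ is a power of $p$, we call a nonconstant form $P$ a \emph{Frobenius form} if
\[
P\circ G=P^D.
\]

\subsection{Equations of least degree}

\begin{propn}\label{forms}
Suppose that $D=p^t$ for a slope $t$ of the model, and let $Z\ne Y$ be a $t$-saturated cycle. Then some Frobenius form vanishes on $\rho(Z)$.
\end{propn}

\begin{proof}
Let $R=k[x_0,\ldots,x_n]$. Choose $c$ such that the $p^c$-th powers of functions on $Y$ are functions on $\PP^n$. Let $J_i$ be the ideal of $\cO_{\PP^n,\rho(Z_i)}$ generated by the $p^c$-th powers of the elements of $\mathfrak m_i$. It is primary to the maximal ideal. Raising \eqref{eq:frobpower} to the power $p^c$ gives
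\[
(f^b)^*J_{i+1}\subseteq J_i^{[D]}.
\]

Let $J\subset R$ be the intersection of the homogeneous primary ideals corresponding to the $J_i$. It is a nonzero proper ideal, whose associated primes are the ideals of the $\rho(Z_i)$. Frobenius is flat on $R$, so $J^{[D]}$ has the same associated primes. Membership in $J^{[D]}$ can therefore be checked at these primes, and we conclude that
\[
P\in J\quad\Longrightarrow\quad P\circ G\in J^{[D]}.
\]

Let $m\ge1$ be the least degree of a nonzero form in $J$. The degree-$Dm$ part of $J^{[D]}$ is spanned over $k$ by the $D$-th powers of the forms of degree $m$ in $J$. So $P\mapsto(P\circ G)^{1/D}$ maps the degree-$m$ part of $J$ to itself. This map is injective and $D^{-1}$-semilinear. By Lang's theorem, a bijective Frobenius-semilinear map of a nonzero finite-dimensional space over an algebraically closed field has a nonzero fixed vector. That vector is the required form.
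\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $\kappa(f)>\trdeg K$, and let $u_1,\ldots,u_\kappa$ be as in the definition of $\kappa(f)$. The identity $u_i\circ f^m=u_i^Q$ shows that the polar locus of $u_i$ is totally invariant under $f^m$. A dense orbit would contain a point $x$ outside these loci. The values $u_i(x)$ satisfy a nontrivial polynomial relation over $\FF_p$, and then so do the values $u_i(f^{mj}(x))=u_i(x)^{Q^j}$, with the same polynomial. So the orbit of $x$ under $f^m$ is not dense, and neither is its orbit under $f$.

Now suppose that $\kappa(f)\le\trdeg K$. If $\trdeg K$ is infinite, we replace $K$ by an algebraically closed field of definition of finite transcendence degree at least $\max(2,n)$. We work over $k=\Fpbar$ if $\trdeg K=1$, and over $k=K$ otherwise. Call $x\in Y(K)$ \emph{admissible} if it is the generic point of an $a$-curve with $a$ large in the first case, or a point of $\mathcal B$ in the second.

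Suppose that the orbit of an admissible point $x$ is not dense. By Lemma \ref{basechange}, Theorem \ref{curves} and Proposition \ref{lift}, its limit set satisfies the hypotheses of Proposition \ref{forms}. So some Frobenius form $P$ vanishes on a tail of the orbit of $\rho(x)$. Since $P\circ G=P^D$, it vanishes at $\rho(x)$. It remains to find an admissible point at which no Frobenius form vanishes.

If there are no Frobenius forms, we are done. Otherwise fix one, say $P_0$. Each Frobenius form $P$ gives a nonzero rational function
\[
u_P=P^{\deg P_0}/P_0^{\deg P},\qquad u_P\circ f^b=u_P^D.
\]
Among these, choose a maximal family $u_1,\ldots,u_r$ that is algebraically independent over $\FF_D$.

This family is algebraically independent over $K$. Indeed, take a shortest linear relation $\sum c_iv_i=0$ among monomials in the $u_j$, with $c_1=1$. Composing with $f^b$ and taking $D$-th roots gives $\sum c_i^{1/D}v_i=0$. By minimality all $c_i$ lie in $\FF_D$, a contradiction. Hence $r\le\kappa(f)\le\trdeg K$.

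We claim that there is an admissible $x$ such that $P_0$ does not vanish at $\rho(x)$ and the values $u_1(x),\ldots,u_r(x)$ are algebraically independent over $\FF_p$.

If $\trdeg K=1$, then $r\le1$. Take an $a$-curve through two points of $U\cap\{P_0\ne0\}$, chosen so that $u_1$ takes different values at them if $r=1$.

If $\trdeg K\ge2$, consider the image of $\mathcal B\cap\{P_0\ne0\}$ in $K^r$ under $(u_1,\ldots,u_r)$. It is Zariski dense, and it is definable in the valued field $K$. By quantifier elimination for algebraically closed valued fields \cite{Robinson}, it contains a product of $r$ open balls. Every ball generates $K$ as a field, and $r\le\trdeg K$. So we can choose algebraically independent elements from these balls one at a time. This proves the claim.

Finally, let $P$ be any Frobenius form. The function $u_P$ is nonzero and algebraic over $\FF_D(u_1,\ldots,u_r)$. So it satisfies an equation $\sum_j\alpha_j(u_1,\ldots,u_r)\,u_P^j=0$, where the $\alpha_j$ are polynomials over $\FF_D$ and $\alpha_0\ne0$. The term $\alpha_0(u_1,\ldots,u_r)$ does not vanish at $x$. Hence $u_P(x)\ne0$, as required.
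\end{proof}

\subsection{Examples}

\begin{eg}
In characteristic $3$, the rational map $f=[x^2y:y^2z:z^2x]$ is inseparable although no cubes appear in it \cite[Example 7.5]{OW}. Its exponents are $(0,1)$. However,
\[
f^2=[(xy)^3:(yz)^3:(zx)^3]
\]
is the composite of Frobenius with a birational map. So both slopes equal $1/2$, and the missing cubes appear in the second iterate.
\end{eg}

\begin{eg}
The polynomial map
\[
f(x,y)=(x^{p^2}+x+y^p,\ y^{p^2}+x^p)
\]
extends to an endomorphism of $\PP^2$ of degree $d=p^2$. If $f(x,y)=(u,v)$, then $x^{p^3}=u^p-v$, and $y^p=u-x-x^{p^2}$. So $f$ is purely inseparable. Like Frobenius, it is a bijection whose critical scheme is all of $\PP^2$.

The differential of every iterate has rank $1$. Hence $f^m$ has exponents $(0,4m)$, and the slopes are $0$ and $4$. Neither equals $\log_pd=2$. By Theorem \ref{polarized}, the map $f$ has a dense orbit over $\overline{\FF_p(t)}$, whereas Frobenius on $\PP^2$ has none.
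\end{eg}

\end{document}
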